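\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[a4paper,text={150mm,230mm},centering]{geometry}
\usepackage[colorlinks]{hyperref}

\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem{corx}[thmx]{Corollary}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{proposition}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\cb}{\mathbb{C}}
\newcommand{\db}{\mathbb{D}}
\newcommand{\ts}{\mathscr{T}}
\newcommand{\ns}{\mathscr{N}}
\newcommand{\ddbar}{\sqrt{-1}\,\partial\bar\partial}
\newcommand{\detp}{\det\nolimits_+}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[Hyperbolicity implies log general type]{Pseudo Kobayashi hyperbolic varieties are of log general type}
\author{Claude}
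\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every pseudo Kobayashi hyperbolic quasi-projective manifold is of log general type. This is one of the two implications in the logarithmic form of a conjecture of Lang. It suffices that the Kobayashi--Royden pseudo-metric be nondegenerate at one very general point, and nothing is assumed near the boundary. We also bound the volume of the log canonical bundle from below in terms of this pseudo-metric, with an optimal constant. In particular, Viehweg's hyperbolicity conjecture is a consequence of the pseudo Kobayashi hyperbolicity of base spaces.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{From hyperbolicity to positivity}
Lang \cite{Lan86} conjectured that a projective variety is of general type if and only if it is Kobayashi hyperbolic modulo a proper subvariety, that is, \emph{pseudo Kobayashi hyperbolic}. The same equivalence is expected for quasi-projective varieties, with log general type in place of general type. Base spaces of smooth families of minimal manifolds with maximal variation are a basic test case. They are of log general type by Viehweg--Zuo \cite{VZ02} and Campana--P\u{a}un \cite{CP19}, and they are pseudo Kobayashi hyperbolic by Deng \cite{Den18}. Both results start from the Higgs bundles of Viehweg--Zuo, but neither was deduced from the other. In this paper we show that the analytic property always implies the algebraic one.

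Let $\db$ be the unit disc. The Kobayashi--Royden pseudo-metric of a complex manifold $U$ is
\[
\kappa_U(p;v):=\inf\{R^{-1}\mid R>0,\ f:\db\to U \text{ holomorphic},\ f(0)=p,\ f'(0)=Rv\}.
\]
We call it \emph{nondegenerate at $p$} if $\kappa_U(p;\cdot)$ dominates a norm on $T_{U,p}$. Equivalently, the derivatives $f'(0)$ of the discs centered at $p$ are bounded. We say that $U$ is Kobayashi hyperbolic modulo $Z$ if $\kappa_U$ is nondegenerate at every point outside $Z$. By Cauchy's estimates, this holds whenever the Kobayashi pseudo-distance separates each point of $U\setminus Z$ from all other points.

\begin{thmx}[Hyperbolicity implies log general type]\label{A}
Let $X$ be a connected compact K\"ahler manifold, let $D$ be a simple normal crossing divisor, possibly empty, and set $U:=X\setminus D$. There is a countable union $\Sigma$ of proper analytic subsets of $X$ with the following property. If $\kappa_U$ is nondegenerate at one point of $U\setminus\Sigma$, then $K_X+D$ is big and $X$ is projective.

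In particular, every pseudo Kobayashi hyperbolic quasi-projective manifold is of log general type.
\end{thmx}

The closest earlier result is the recent solution by OpenAI \cite{OAI26} of Kobayashi's conjecture that a compact K\"ahler manifold without entire curves has ample canonical bundle. See Iwai \cite{Iwa26} for an exposition, and Qin--Tian \cite{QT26} for the removal of the K\"ahler hypothesis. Before that, such conclusions were known under curvature assumptions, by Wu--Yau \cite{WY16} and Tosatti--Yang \cite{TY17} in the compact case and by Guenancia \cite{Gue22} in the quasi-projective case. Theorem~\ref{A} allows a boundary divisor, along which the hyperbolicity need not be uniform. It also allows an exceptional locus, which may contain rational curves and on which $K_X+D$ need not be nef.

\subsection{Main tools: extremal discs of finite Green energy}
We use the variational method of \cite{OAI26}. One maximizes a functional on holomorphic discs which rewards the derivative at the center and penalizes the area. One then takes the second variation along a holomorphic frame that is orthonormal on the boundary circle. This scheme is due to \cite{OAI26}, as is the use of dilations to obtain boundary regularity.

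In that work, hyperbolicity at all points supplies the compactness of the space of discs. Here a maximizing sequence may develop bubbles. They cannot be discarded: they may have negative degree, and the disc that remains may meet $D$. We therefore add a second penalty, the \emph{Green energy} of the area measure, which tends to infinity when a bubble forms. The main observation is that its second variation is bounded above in terms of the \emph{boundary values} of the variation field (Lemma~\ref{energy}).

A second difference is that we normalize the frame by an arbitrary hermitian metric on $T_X(-\log D)$, unrelated to the K\"ahler form (Lemma~\ref{frame}). This gives a lower bound for every supersolution of the K\"ahler--Einstein equation (Theorem~\ref{D}). Perron's method, in the viscosity setting of Eyssidieux--Guedj--Zeriahi \cite{EGZ11}, then produces a positive current. Neither nefness nor the minimal model program is needed.

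\subsection{A sharp lower bound for the volume}
We identify a real $(1,1)$-form $\alpha=\sqrt{-1}\sum\alpha_{j\bar k}\,dx_j\wedge d\bar x_k$ with the hermitian form $\alpha(v)=\sum\alpha_{j\bar k}v_j\bar v_k$.

\begin{thmx}[Volume inequality]\label{B}
Let $X$, $D$, $U$ be as in Theorem~\ref{A}, and $n:=\dim X$. Let $q$ be a measurable semi-positive $(1,1)$-form on $U$ such that $q(v)\leqslant\kappa_U(x;v)^2$ for all $x\in U$ and $v\in T_{U,x}$. Then
\[
\vol(K_X+D)\geqslant\Big(\frac{n+1}{2\pi}\Big)^n\int_Uq^n .
\]
\end{thmx}

Equality holds for compact ball quotients with $q=\kappa_U^2$. The form $q$ need not be closed. Since the hypothesis passes to subvarieties, we obtain the following.

\begin{corx}\label{C}
Let $U$ be a Zariski open subset of a projective manifold $X$, and let $Y\subset U$ be an irreducible subvariety of dimension $d\geqslant1$. Let $(\overline Y,D_Y)$ be a log smooth compactification of a desingularization of $Y$.
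\begin{enumerate}
\item[(i)] If $U$ is Kobayashi hyperbolic modulo a subvariety $Z$ and $Y\not\subset Z$, then $K_{\overline Y}+D_Y$ is big.
\item[(ii)] If $\kappa_U^2\geqslant\omega$ for a K\"ahler form $\omega$ on $X$, then
$\vol(K_{\overline Y}+D_Y)\geqslant\big(\frac{d+1}{2\pi}\big)^d\int_Y\omega^d$.
\end{enumerate}
\end{corx}

The hypothesis of (ii) says that $U$ is hyperbolically embedded in $X$.

\begin{rem}
For the base of a smooth family of minimal manifolds with maximal variation, the proof of \cite[Theorem B]{Den18} bounds $\kappa_U$ from below by a Finsler metric that is continuous and positive definite on a Zariski open set. Theorem~\ref{A} thus recovers Viehweg's hyperbolicity conjecture without the generic semi-positivity theorem of \cite{CP19}.

We do not prove the opposite implication of Lang's conjecture. For recent progress on it in dimension two, see \cite{Ent26}. Note also that $\kappa_U(p;\cdot)$ is only upper semi-continuous. Our proof uses nondegeneracy as defined above, and not merely the nonvanishing of $\kappa_U(p;v)$ for each $v\neq0$.
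\end{rem}

\section{Proofs of the theorems}
We first fix the notation and recall the results that we use. We then prove a reverse Schwarz lemma, Theorem~\ref{D}, and deduce from it the statements of the introduction.

\subsection{Preliminaries}
Fix a K\"ahler form $\omega$ on $X$, and write $\ts:=T_X(-\log D)$. We regard $(1,1)$-forms on $X$ also as hermitian forms on $\ts$, through the natural map $\ts\to T_X$. For a hermitian form $\alpha$ on $\ts_x$, let $\det\alpha$ be the induced form on the line $\det\ts_x$. Put $\detp\alpha:=\det\alpha$ if $\alpha$ is semi-positive, and $\detp\alpha:=0$ otherwise. The function $\detp$ is continuous and nondecreasing.

For a smooth hermitian metric $\Omega$ on $\det\ts$, set $\theta_\Omega:=\ddbar\log\Omega(e)$, where $e$ is a local holomorphic frame. This form represents $2\pi c_1(K_X+D)$.

\begin{dfn}
Let $t\geqslant0$. The metric $\Omega$ is \emph{$t$-admissible} at $x$ if
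\[
\detp(\theta_\Omega+t\omega)<\Omega\qquad\text{on }\det\ts_x .
\]
\end{dfn}

This condition is open in $x$, in $t$ and in the $2$-jet of $\Omega$. It is automatic for $x\in D$, since $\ts_x\to T_{X,x}$ then has a kernel.

Let $H^2$ be the Hardy space of $\db$, and let $\mathcal H$ be the algebra of holomorphic functions $g$ on $\db$ with $g'\in H^2$. Such a function is continuous on $\overline\db$. Its boundary function lies in $W^{1,2}(\partial\db)$, with derivative $\sqrt{-1}\,zg'(z)$. We write $\oint$ for the mean value over $\partial\db$, and $dS$ for Lebesgue measure. We shall use the following results.

\begin{enumerate}
\item[(R1)] \cite[Lemma 4.3.1]{MS12} There are $\varepsilon_0,C>0$ such that a holomorphic map $f$ from a disc $B(z,r)$ to $X$ of area less than $\varepsilon_0$ satisfies $\omega(f'(z))\leqslant Cr^{-2}\int_{B(z,r)}f^*\omega$.
\item[(R2)] \cite[Theorem 1.2]{For07} The graph of a continuous map $\overline\db\to X$ that is holomorphic on $\db$ has a Stein neighborhood $\ns\subset\cb\times X$ which is biholomorphic over $\cb$ to an open subset of $\cb\times\cb^n$ with convex fibers.
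\item[(R3)] \cite[Chapters II and V]{CG81} A positive definite hermitian matrix function $\Gamma$ of class $W^{1,2}$ on $\partial\db$ admits a spectral factorization: there is $a\in{\rm GL}_n(\mathcal H)$ with $a\Gamma a^*=I$ on $\partial\db$.
\item[(R4)] \cite{Dem92} A big class, that is, a class containing a K\"ahler current, contains one whose local potentials are finite outside a proper analytic subset.
\item[(R5)] \cite[Theorems 1.2 and 4.7]{Bou02} Let $\Theta$ be a closed positive $(1,1)$-current on $X$, with absolutely continuous part $\Theta_{\rm ac}$. If $\int_X\Theta_{\rm ac}^n>0$, then its class is big. If this class is $2\pi c_1(L)$ for a line bundle $L$, then $(2\pi)^n\vol(L)\geqslant\int_X\Theta_{\rm ac}^n$.
\end{enumerate}

The set $\ns$ in (R2) has the homotopy type of an open subset of $\cb$. Hence closed real $(1,1)$-forms on $\ns$ have global potentials, and holomorphic vector bundles on $\ns$ are trivial by the Oka--Grauert principle.

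\subsection{The Green energy of a disc}
For a holomorphic map $f:\db\to X$, let $\mu_f:=\pi^{-1}\omega(f')\,dS$. With the Green function $G(z,w):=\log\big|\frac{1-\bar wz}{z-w}\big|^2$, define
\[
A(f):=\mu_f(\db),\qquad P_f(z):=\int_\db G(z,w)\,d\mu_f(w),\qquad E(f):=\int_\db P_f\,d\mu_f .
\]
We call $E(f)\in[0,\infty]$ the \emph{Green energy} of $f$. If $A(f)<\infty$, then $(P_f)_{z\bar z}=-\omega(f')$, and for a smooth real $(1,1)$-form $\alpha$ we set
\[
T_\alpha(f):=\frac1\pi\int_\db\log\frac1{|z|^2}\,\alpha(f')\,dS .
\]
Jensen's formula reads $\oint u-u(0)=\frac1\pi\int_\db\log\frac1{|z|^2}\,u_{z\bar z}\,dS$. Write $f_r(z):=f(rz)$ for $0<r<1$. The Green function of a smaller disc is smaller, so $E(f_r)$ increases to $E(f)$ as $r\to1$.

\begin{lem}\label{energy}
Let $F(z,s)$ be a holomorphic map to $X$, defined near $\overline\db\times\{|s|\leqslant\sigma\}$, and put $f^s:=F(\cdot,s)$. Then
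\[
\partial_s\partial_{\bar s}E(f^s)\leqslant2A(f^s)\max_{|z|=1}\omega(\partial_sF).
\]
\end{lem}

\begin{proof}
Write $F^*\omega=\ddbar u$. Let $H(\cdot,s)$ be the harmonic function on $\db$ with the same boundary values as $u(\cdot,s)$. Then $P:=H-u$ is equal to $P_{f^s}$, and
\[
\pi E(f^s)=\int_\db Pu_{z\bar z}\,dS=\int_\db|P_z|^2\,dS .
\]
The function $P$ and all its derivatives in $s$ and $\bar s$ vanish on $\partial\db$. Integration by parts gives $\int|P_{zs}|^2=\int|P_{z\bar s}|^2$, and hence
\[
\pi\,\partial_s\partial_{\bar s}E(f^s)=2\int_\db|P_{z\bar s}|^2\,dS+2\int_\db P_{s\bar s}\,u_{z\bar z}\,dS .
\]
The function $H_{z\bar s}$ is holomorphic in $z$. The function $P_{z\bar s}=\partial_z(P_{\bar s})$ is orthogonal in $L^2(\db)$ to holomorphic functions, again by integration by parts. Since $u_{z\bar s}=H_{z\bar s}-P_{z\bar s}$ and $u$ is plurisubharmonic,
\[
\int_\db|P_{z\bar s}|^2\,dS\leqslant\int_\db|u_{z\bar s}|^2\,dS\leqslant\int_\db u_{s\bar s}\,u_{z\bar z}\,dS .
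\]
Therefore $\pi\,\partial_s\partial_{\bar s}E(f^s)\leqslant2\int_\db H_{s\bar s}\,u_{z\bar z}\,dS$. Finally, $H_{s\bar s}$ is harmonic in $z$ with boundary values $\omega(\partial_sF)$, so the maximum principle concludes the proof.
\end{proof}

\subsection{A reverse Schwarz lemma}

\begin{thmx}[Reverse Schwarz lemma]\label{D}
Let $t\geqslant0$, let $\Omega$ be $t$-admissible on $X$, and let $p\in U$. Assume that the class of $\theta_\Omega+t\omega$ contains a closed positive current whose local potentials are finite at $p$. If $q$ is a positive definite hermitian form on $T_{U,p}$ with $q\leqslant\kappa_U(p;\cdot)^2$, then
\[
\Omega(p)\geqslant(n+1)^n\det q .
\]
\end{thmx}

We keep these assumptions until the end of this subsection, and put $\theta:=\theta_\Omega+t\omega$.

There is a smooth hermitian metric $h$ on $\ts$ with
\begin{equation}\label{h}
\det h\leqslant\Omega,\qquad \tr_h\theta\leqslant n .
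\end{equation}
Indeed, at each point admissibility provides a positive definite form $h_x>\theta$ with $\det h_x<\Omega$. These inequalities persist nearby, and they imply \eqref{h}. Glue the \emph{dual} metrics by a partition of unity. This preserves \eqref{h}, because $\tr_h\theta$ is linear in the dual metric $h^*$ and $\log\det h^*$ is concave.

Fix $0<\lambda<1$. On a neighborhood of $\{q\leqslant1\}\subset T_{U,p}$, consider
\[
\Phi(v):=-(n+1)\log\big(1-\lambda q(v)\big).
\]
Its Levi form $Q_v$ at $v$ is positive definite, and
\begin{equation}\label{levi}
\det Q_v=\big((n+1)\lambda\big)^ne^{\Phi(v)}\det q .
\end{equation}
Let $\mathscr D$ be the set of holomorphic maps $f:\db\to U$ with $f(0)=p$ and $A(f)<\infty$. Each of them satisfies $q(f'(0))\leqslant1$. For $0<\delta<1$, define $J_\delta:\mathscr D\to[-\infty,\infty)$ by
\[
J_\delta(f):=\Phi(f'(0))-T_\theta(f)-\delta\big(A(f)+E(f)\big).
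\]
From now on, $C$ denotes constants that are independent of $\delta$ and $f$.

\begin{lem}\label{exist}
The functional $J_\delta$ attains its maximum $m_\delta$ on $\mathscr D$, and $m_\delta\geqslant0$. If $f_{(\delta)}$ is a maximizer, then $\delta A(f_{(\delta)})\to0$ as $\delta\to0$.
\end{lem}

\begin{proof}
By assumption there is a $\theta$-plurisubharmonic function $\varphi\leqslant0$ on $X$ with $\varphi(p)>-\infty$. Jensen's formula for $\varphi\circ f_r$ gives $T_\theta(f_r)\geqslant\varphi(p)$, hence $T_\theta(f)\geqslant\varphi(p)$, for all $f\in\mathscr D$. Thus
\begin{equation}\label{coercive}
J_\delta(f)\leqslant C-\delta\big(A(f)+E(f)\big).
\end{equation}
The constant disc shows that the supremum $m_\delta$ is nonnegative.

Let $(f_j)$ be a maximizing sequence. By \eqref{coercive}, $A(f_j)$ and $E(f_j)$ are bounded. For a disc $B\Subset\db$ we have
\[
\mu_{f_j}(B)^2\inf_{B\times B}G\leqslant E(f_j),
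\]
and the infimum tends to infinity as $B$ shrinks to a point of $\db$. So each point of $\db$ has a neighborhood on which all the $f_j$ have area less than $\varepsilon_0$. By (R1), a subsequence converges locally uniformly to a holomorphic map $f:\db\to X$ with $f(0)=p$. By Hurwitz's theorem, applied to local equations of $D$, the set $f^{-1}(D)$ is both open and closed. Hence it is empty.

By Fatou's lemma, $A(f)<\infty$ and $E(f)\leqslant\liminf E(f_j)$. The form $\log\frac1{|z|^2}\,\theta+\delta\omega$ is positive for $|z|$ close to $1$. Fatou's lemma near $\partial\db$, together with the uniform convergence of the derivatives elsewhere, gives
\[
T_\theta(f)+\delta A(f)\leqslant\liminf\big(T_\theta(f_j)+\delta A(f_j)\big).
\]
Thus $f\in\mathscr D$ is a maximizer.

Finally, $m_\delta$ increases as $\delta$ decreases, and it is bounded by \eqref{coercive}. Hence it converges as $\delta\to0$. Testing $J_{\delta/2}$ on $f_{(\delta)}$ gives $\delta A(f_{(\delta)})\leqslant2(m_{\delta/2}-m_\delta)\to0$.
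\end{proof}

In the next two lemmas, $f$ is a maximizer of $J_\delta$ and $A:=A(f)$.

\begin{lem}\label{boundary}
The map $f$ extends continuously to a map $\overline\db\to X$. In the coordinates of {\rm(R2)} its components belong to $\mathcal H$, and
\begin{equation}\label{length}
\delta\oint\omega(f')\leqslant C(1+A).
\end{equation}
\end{lem}

\begin{proof}
Let $\frac12\leqslant r<1$. We have $E(f_r)\leqslant E(f)$, and
\[
|\Phi(f'(0))-\Phi(rf'(0))|\leqslant C(1-r),\qquad |T_\theta(f)-T_\theta(f_r)|\leqslant CA\log\frac1{r^2}.
\]
So the inequality $J_\delta(f_r)\leqslant J_\delta(f)$ yields
\begin{equation}\label{annulus}
\delta\,\mu_f\big(\{r<|z|<1\}\big)\leqslant C(1+A)(1-r).
\end{equation}
Apply (R1) to the discs of center $z$ and radius $(1-|z|)/2$. We obtain $\omega(f'(z))=O\big((1-|z|)^{-1}\big)$. Hence $f_r$ converges uniformly on $\overline\db$ as $r\to1$, and $f$ extends continuously.

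Let $g:\overline\db\to\cb^n$ represent $f$ in the coordinates of (R2). By \eqref{annulus}, the integral of $|g'|^2$ over $\{r<|z|<1\}$ is $O(1-r)$. The circular means of $|g'|^2$ are increasing, so they are bounded, that is, $g'\in H^2$. In particular the circular means of $\omega(f')$ converge to $\oint\omega(f')$. Dividing \eqref{annulus} by $1-r$ and letting $r\to1$ gives \eqref{length}.
\end{proof}

The circle $f(\partial\db)$ may meet $D$. This does no harm, because $\ts$ and $h$ are defined on all of $X$. Choose a holomorphic frame $\xi_1,\dots,\xi_n$ of the pull-back of $\ts$ to $\ns$, and let $\nabla$ be the Chern connection of $(f^*\ts,f^*h)$.

\begin{lem}\label{frame}
There is $a\in{\rm GL}_n(\mathcal H)$ such that the sections $B_j(z):=\sum_ka_{jk}(z)\,\xi_k(z,f(z))$ are $h$-orthonormal on $\partial\db$. They satisfy
\begin{gather}
\Omega\big(B_1(0)\wedge\dots\wedge B_n(0)\big)\geqslant e^{-T_\theta(f)},\label{det}\\
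\oint|\nabla_zB_j|_h\leqslant CA\qquad(j=1,\dots,n).\label{nabla}
\end{gather}
\end{lem}

\begin{proof}
By Lemma~\ref{boundary}, the Gram matrix of the $\xi_k$ along $f|_{\partial\db}$ is of class $W^{1,2}$. So (R3) provides $a$.

The function $\log\Omega(B_1\wedge\dots\wedge B_n)$ is continuous on $\overline\db$, and nonnegative on $\partial\db$ by \eqref{h}. Its derivative $\partial_z\partial_{\bar z}$ equals $\theta_\Omega(f')\leqslant\theta(f')$. Jensen's formula gives \eqref{det}.

The sections $\nabla_zB_j$ have radial limits almost everywhere on $\partial\db$. There we write $z\nabla_zB_j=\sum_kM_{jk}B_k$. The covariant derivative of $B_j$ along the circle is $\sqrt{-1}\,z\nabla_zB_j$. Since the frame is orthonormal on the circle, the matrix $M$ is hermitian.

Let $c\in\cb^n$ be a unit vector, and put $u:=\log|\sum c_jB_j|_h^2$. This function is continuous on $\overline\db$ and vanishes on $\partial\db$. The curvature of $(\ts,h)$ is bounded on $X$, so $u_{z\bar z}\geqslant-C\omega(f')$. Hence $u-CP_f$ is subharmonic, and the maximum principle gives $u\leqslant CP_f$. At almost every $z\in\partial\db$, and for all $c$, it follows that
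\[
-2\sum_{j,k}M_{jk}c_j\bar c_k=\lim_{r\to1}\frac{u(rz)}{1-r}\leqslant C\,\Pi(z),
\qquad\text{where }\Pi(z):=\liminf_{r\to1}\frac{P_f(rz)}{1-r}.
\]
The same argument applies to the dual frame of $f^*\ts^*$, for which $M$ is replaced by $-{}^tM$. Thus $\|M\|\leqslant C\,\Pi$. The mean of $P_f$ over $\{|z|=r\}$ is at most $A\log(1/r^2)$, so Fatou's lemma gives $\oint\Pi\leqslant2A$. This proves \eqref{nabla}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{D}]
Let $f$ be a maximizer of $J_\delta$, with the frame $B_1,\dots,B_n$ of Lemma~\ref{frame}, and fix $j$. For fixed $z$, the $\xi_k(z,\cdot)$ are holomorphic vector fields near $f(z)$ that are tangent to $D$. For small $s\in\cb$, let $F(z,s)$ be the image of $f(z)$ under the time-one flow of the vector field
\[
s\,z\sum_ka_{jk}(z)\,\xi_k(z,\cdot).
\]
The map $F$ is continuous for $z\in\overline\db$, holomorphic in $s$, and holomorphic in $z\in\db$. These flows preserve $D$ and its complement, so $f^s:=F(\cdot,s)$ maps $\db$ into $U$. Its components lie in $\mathcal H$, so it has finite area. Hence $f^s\in\mathscr D$, and
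\[
(f^s)'(0)=f'(0)+sB_j(0),\qquad\partial_sF(z,0)=zB_j(z).
\]
We compute the second variation of each term of $J_\delta$. For the first term,
\[
\partial_s\partial_{\bar s}\Phi\big((f^s)'(0)\big)\big|_{s=0}=Q_{f'(0)}(B_j(0)).
\]

Let $\phi$ and $\rho$ be potentials of the pull-backs of $\theta$ and $\omega$ to $\ns$. By the formulas of Jensen and Stokes,
\[
T_\theta(f^s)=\oint\phi\big(z,F(z,s)\big)-\phi(0,p),\qquad
A(f^s)=\oint{\rm Re}\Big(z\,\partial_z\big[\rho(z,F(z,s))\big]\Big).
\]
The second integrand is affine in the $L^2$ functions $g'$, $a'$ and their conjugates, with coefficients that are continuous in $z$ and smooth in $s$. So both expressions are smooth in $s$ and can be differentiated under the integral sign. We get
\[
\partial_s\partial_{\bar s}T_\theta(f^s)\big|_{s=0}=\oint\theta(B_j),\qquad
\partial_s\partial_{\bar s}A(f^s)\big|_{s=0}=\oint{\rm Re}\big(z\,\partial_z[\omega(zB_j)]\big).
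\]
Now $\omega$ is a smooth hermitian form on $\ts$ over the compact manifold $X$, and $|B_j|_h=1$ on $\partial\db$. The last integrand is therefore at most $C(1+|\nabla_zB_j|_h+\omega(f')^{1/2})$. Put $\tau:=\delta(1+A(f))$. By \eqref{length}, \eqref{nabla} and the Cauchy--Schwarz inequality,
\[
\delta\,\partial_s\partial_{\bar s}A(f^s)\big|_{s=0}\leqslant C(\tau+\sqrt\tau).
\]

For the Green energy, apply Lemma~\ref{energy} to $F(rz,s)$. For $s$ near $0$ and $r$ near $1$, continuity gives $A(f^s)\leqslant1+A(f)$ and $\omega(\partial_sF)\leqslant C$ on $\{|z|=r\}$. Hence $\partial_s\partial_{\bar s}E\big((f^s)_r\big)\leqslant C(1+A(f))$ there. By monotone convergence as $r\to1$, for all small $\sigma>0$,
\[
\frac1{2\pi}\int_0^{2\pi}E\big(f^{\sigma e^{\sqrt{-1}\,\beta}}\big)\,d\beta\leqslant E(f)+C\big(1+A(f)\big)\sigma^2 .
\]

Since $f$ is a maximizer, the mean of $J_\delta(f^s)$ over $\{|s|=\sigma\}$ is at most $J_\delta(f)$. Divide by $\sigma^2$, let $\sigma\to0$, and sum over $j$. By \eqref{h} we find
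\begin{equation}\label{trace}
\sum_{j=1}^nQ_{f'(0)}(B_j(0))\leqslant\oint\tr_h\theta+C(\tau+\sqrt\tau)\leqslant n+C(\tau+\sqrt\tau).
\end{equation}
On the other hand, the inequality of arithmetic and geometric means, combined with \eqref{levi} and \eqref{det}, gives
\[
\Big(\frac1n\sum_{j=1}^nQ_{f'(0)}(B_j(0))\Big)^n\geqslant\big((n+1)\lambda\big)^n\,\frac{\det q}{\Omega(p)}\;e^{\Phi(f'(0))-T_\theta(f)} .
\]
The exponent is at least $J_\delta(f)\geqslant0$. By Lemma~\ref{exist}, $\tau\to0$ as $\delta\to0$. So \eqref{trace} implies $\big((n+1)\lambda\big)^n\det q\leqslant\Omega(p)$. Letting $\lambda\to1$ proves the theorem.
\end{proof}

\subsection{The envelope of admissible metrics}
Fix $t\geqslant0$ and a smooth metric $\Omega_0$ on $\det\ts$. For a smooth function $\varphi$, put $\theta_\varphi:=\theta_{\Omega_0}+t\omega+\ddbar\varphi$. We call $\varphi$ admissible if $e^\varphi\Omega_0$ is $t$-admissible, that is, if $\detp\theta_\varphi<e^\varphi\Omega_0$. Large constants are admissible on $X$.

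\begin{lem}\label{glue}
Let $\varphi_1$ and $\varphi_2$ be smooth near a compact set $K\subset X$ and admissible on $K$, and let $\varepsilon>0$. There is a smooth function $\varphi$, admissible on $K$, such that $\varphi\leqslant\min(\varphi_1,\varphi_2)+\varepsilon$, and $\varphi=\varphi_1$ wherever $\varphi_1\leqslant\varphi_2-\varepsilon$.
\end{lem}

\begin{proof}
Adding a positive constant preserves admissibility. By Sard's theorem, after adding to $\varphi_2$ a positive constant less than $\varepsilon$, we may assume that $0$ is a regular value of $w:=\varphi_1-\varphi_2$. Choose a smooth convex function $\chi$ on $\mathbb R$ with $\chi(x)=\max(x,0)$ for $|x|\geqslant1$ and $\chi''>0$ on $(-1,1)$. For $0<\eta<\varepsilon$, set $\varphi:=\varphi_1-\eta\chi(w/\eta)$. This function has the two stated properties, and it remains to check admissibility for small $\eta$.

Where $|w|\geqslant\eta$, the $2$-jet of $\varphi$ is that of $\varphi_1$ or of $\varphi_2$. Where $|w|<\eta$, we have $\varphi\geqslant\varphi_i-2\eta$ for $i=1,2$, and
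\[
\theta_\varphi=(1-\chi')\,\theta_{\varphi_1}+\chi'\,\theta_{\varphi_2}-\eta^{-1}\chi''\,\sqrt{-1}\,\partial w\wedge\bar\partial w .
\]
Since $\detp$ is continuous and nondecreasing and $K$ is compact, there is $\gamma>0$ such that, for all small $\eta$, the function $\varphi$ is admissible wherever $\chi'\leqslant\gamma$ or $\chi'\geqslant1-\gamma$. At the remaining points, $\chi''$ and $|\partial w|$ are bounded below by a positive constant independent of $\eta$. For small $\eta$ the form $\theta_\varphi$ then has a negative direction in $T_X$, and $\detp\theta_\varphi=0$.
\end{proof}

\begin{proposition}\label{perron}
Let $\psi$ be the pointwise infimum of all smooth functions that are admissible on $X$. Assume that $\psi$ is finite at some point of $U$. Then $\theta_{\Omega_0}+t\omega+\ddbar(\psi|_U)$ extends to a closed positive current $\Theta$ on $X$ in the class of $\theta_{\Omega_0}+t\omega$, and
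\[
\det\Theta_{\rm ac}\geqslant e^\psi\Omega_0>0\qquad\text{almost everywhere on }U .
\]
\end{proposition}

\begin{proof}
The function $\psi$ is upper semi-continuous and bounded above. We first prove the following claim: if a smooth function $\phi$ satisfies $\phi\geqslant\psi$ near $x_0\in U$ and $\phi(x_0)=\psi(x_0)$, then $\detp\theta_\phi\geqslant e^\phi\Omega_0$ at $x_0$.

Suppose not. In coordinates centered at $x_0$, the function $\phi_1:=\phi+c(|x|^2-r^2/2)$ is then admissible on the ball $K:=\{|x|\leqslant r\}$, for small $c,r>0$. It satisfies $\phi_1>\psi$ on $\partial K$ and $\phi_1(x_0)<\psi(x_0)$. Near each point of $\partial K$, some admissible function on $X$ is smaller than $\phi_1$. By compactness and Lemma~\ref{glue}, applied on $X$, there is one admissible function $\varphi_1$ on $X$ with $\varphi_1<\phi_1$ on $\partial K$. Apply Lemma~\ref{glue} to $\varphi_1$ and $\phi_1$ on $K$, with $\varepsilon$ small, and extend the result by $\varphi_1$ outside $K$. We obtain an admissible function on $X$ whose value at $x_0$ is less than $\psi(x_0)$. This contradiction proves the claim.

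The rest is the usual passage from viscosity inequalities to inequalities of currents; see \cite{EGZ11}. Work in a small coordinate ball of $U$, and let $w$ be the sum of $\psi$ and a local potential of $\theta_{\Omega_0}+t\omega$. Write $e^\psi\Omega_0(\partial_{x_1}\wedge\dots\wedge\partial_{x_n})=b\,e^w$, with $b$ smooth and positive. Put
\[
w_N:=\max(w,-N),\qquad w_N^\varepsilon(x):=\sup_y\big(w_N(y)-|x-y|^2/\varepsilon\big).
\]
On a smaller ball, $w_N^\varepsilon$ is semiconvex and decreases to $w_N$ as $\varepsilon\to0$. The supremum is attained at a point $y$ with $|x-y|=O(\sqrt\varepsilon)$.

By Alexandrov's theorem, $w_N^\varepsilon$ is twice differentiable at almost every $x$. A function touching $w_N^\varepsilon$ from above at $x$ yields, after translation and addition of a constant, a function touching $w_N$ from above at $y$. If $w_N(y)=-N$, the latter function has a local minimum at $y$. Otherwise it touches $w$, and the claim applies. In both cases the complex Hessian of $w_N^\varepsilon$ at $x$ is semi-positive. If moreover $w(x)>-N$, then $w_N(y)\geqslant w_N^\varepsilon(x)\geqslant w(x)$, so we are in the second case, and this Hessian has determinant at least $b(y)e^{w(x)}$.

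The singular part of the distributional Hessian of a semiconvex function is semi-positive. Hence $w_N^\varepsilon$ is plurisubharmonic, and $w$ is plurisubharmonic or identically $-\infty$. The latter case is excluded, since $U$ is connected and $\psi$ is finite somewhere on $U$. For every constant positive definite matrix $(c_{jk})$ of determinant $1$, the inequality of arithmetic and geometric means gives, after letting $\varepsilon\to0$ and then $N\to\infty$,
\[
\sum_{j,k}c_{jk}\,\frac{\partial^2w}{\partial x_j\partial\bar x_k}\geqslant n\,(be^w)^{1/n}
\]
as measures. Take absolutely continuous parts, and let $(c_{jk})$ run through a countable dense set. This proves the inequality for $\det\Theta_{\rm ac}$. Finally, $\psi|_U$ is bounded above, so it extends across $D$ to a $(\theta_{\Omega_0}+t\omega)$-plurisubharmonic function.
\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof of Theorems~\ref{A} and \ref{B}]
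Let $t_0$ be the infimum of those $t\geqslant0$ for which the class $\alpha_t:=2\pi c_1(K_X+D)+t\{\omega\}$ is big. For each integer $k\geqslant1$, use (R4) to choose a closed positive current in $\alpha_{t_0+1/k}$ whose potentials are finite outside a proper analytic subset $\Sigma_k$. Set $\Sigma:=\bigcup_k\Sigma_k$. Let $\psi$ be the envelope of Proposition~\ref{perron} for $t=t_0$.

Let $p\in U\setminus\Sigma$, and let $q_p$ be a positive definite hermitian form with $q_p\leqslant\kappa_U(p;\cdot)^2$. A metric that is $t_0$-admissible on $X$ is also $(t_0+1/k)$-admissible for large $k$, by compactness. Theorem~\ref{D} applies to it, and taking the infimum gives
\begin{equation}\label{final}
e^{\psi(p)}\Omega_0(p)\geqslant(n+1)^n\det q_p .
\end{equation}

If $\kappa_U$ is nondegenerate at some $p\in U\setminus\Sigma$, then such a form $q_p$ exists, so $\psi(p)>-\infty$. By Proposition~\ref{perron}, the class $\alpha_{t_0}$ contains a closed positive current $\Theta$ with $\int_X\Theta_{\rm ac}^n>0$. By (R5), $\alpha_{t_0}$ is big. Bigness is an open condition, so $t_0=0$ and $K_X+D$ is big. Then $X$ is K\"ahler and Moishezon, hence projective. For a pseudo Kobayashi hyperbolic quasi-projective manifold, apply this to a log smooth compactification and a very general point. This proves Theorem~\ref{A}.

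For Theorem~\ref{B} we may assume that $\int_Uq^n>0$. Then $q$ is positive definite on a set of positive measure. This set meets $U\setminus\Sigma$, so the preceding paragraph applies, and $t_0=0$. By Proposition~\ref{perron} and \eqref{final}, we have $\Theta_{\rm ac}^n\geqslant(n+1)^nq^n$ almost everywhere. Now (R5) gives
\[
(2\pi)^n\vol(K_X+D)\geqslant\int_X\Theta_{\rm ac}^n\geqslant(n+1)^n\int_Uq^n .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Corollary~\ref{C}]
Put $Y':=\overline Y\setminus D_Y$, and let $\nu:Y'\to U$ be the natural map. Holomorphic maps decrease the Kobayashi--Royden pseudo-metric, so $\kappa_{Y'}\geqslant\nu^*\kappa_U$. In case (i), $\kappa_{Y'}$ is therefore nondegenerate on the nonempty Zariski open set of points outside $\nu^{-1}(Z)$ at which $\nu$ is an immersion, and Theorem~\ref{A} applies. In case (ii), apply Theorem~\ref{B} to $Y'$ with $q=\nu^*\omega$.
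\end{proof}

\end{document}
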